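\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Loc}{\operatorname{Loc}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\colim}{\operatorname*{colim}}

\begin{document}

\title{The Morava $E$-theory of $BPGL_n$ at Height Two}
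\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n$ and every prime $p$, we determine the height two Morava $E$-theory of $BPGL_n$ as a module over that of $K(\Z,3)$. It is a product, with explicit multiplicities, of the $E$-theories of the spaces $K(\Z/p^j,2)$ with $p^j\mid n$. In particular it is torsion-free, and the second Morava $K$-theory of $BPGL_n$ is concentrated in even degrees.

We deduce that for every compact connected Lie group whose simple factors are of type $A$, the height two $E$-theory of the classifying space is even, torsion-free, and detected on abelian subgroups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{SecIntro}
Let $PGL_n$ be the projective linear group over $\C$, and $PU_n$ its maximal compact subgroup. We write $X_n$ for $BPU_n\simeq BPGL_n$. The Brauer class of the universal bundle is a map
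\[\chi:X_n\rightarrow\cK:=K(\Z,3),\]
with homotopy fiber $BU_n$.

At a prime $p$ dividing $n$, the cohomology of $X_n$ is notoriously complicated. The case of $n=p$ is well understood. Vistoli \cite{Vi} described the integral cohomology and the Chow ring. Kono and Yagita \cite{KoYa} (for $p=3$) and Kameko and Yagita \cite{KaYa} (for odd $p$) computed the Brown--Peterson cohomology and found that it vanishes in odd degrees. For general $n$, Gu \cite{Gu1}, \cite{Gu2} constructed $p$-torsion classes $y_{p,k}$ by pulling back along $\chi$, and lifted them to the Chow ring. In \cite{Gu3} he studied the Brown--Peterson cohomology in degrees at most $2p+2$. New phenomena appear when $p^2\mid n$. For instance, Fan \cite{Fa} showed that the mod $p$ cohomology need not then be detected on elementary abelian subgroups.

Two theories are known on $X_n$ for all $n$, namely rational cohomology and complex $K$-theory. These are the chromatic heights $0$ and $1$, and neither sees the classes $y_{p,k}$. This paper treats height $2$, the height of elliptic cohomology, which is the first at which $\cK$ has nontrivial Morava $K$-theory.

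Fix a prime $p$ and put $\kappa=\overline{\mathbb{F}}_p$. Let $E$ be the Lubin--Tate spectrum of a formal group of height $2$ over $\kappa$. It is even and $2$-periodic, and $E_0=W(\kappa)[[u_1]]$ has maximal ideal $\m=(p,u_1)$. Let $K_d\simeq K(\Z/d,2)$ be the homotopy fiber of multiplication by $d$ on $\cK$. By the work of Ravenel and Wilson, recalled in Section \ref{SecEM}, there is a class $w\in E^0(\cK)$ such that
\[E^0(K_d)=\Lambda_d:=E_0[w]/(w^d-1)\]
for every power $d$ of $p$. The class $w-1$ plays the role at height two that $y_{p,0}$ plays in singular cohomology.

\begin{theorem}\label{thmMain}
Let $n\geq1$, and let $q$ be the largest power of $p$ dividing $n$.
\begin{enumerate}
\item The groups $E^*(BPGL_n)$ and $K(2)^*(BPGL_n)$ vanish in odd degrees.
\item There is an isomorphism of $E_0[w]$-modules
\[E^0(BPGL_n)\cong\prod_{d\mid q}\Lambda_d^{\,I_d},\]
where the set $I_d$ has one element if $d=n$, and is countably infinite if $d<n$.
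\end{enumerate}
\end{theorem}

The decomposition comes from a splitting of spectra, which persists under base change. For a space $Y$ put $E[Y]=L_{K(2)}(E\wedge Y_+)$. The extension $SU_n\to PU_n$ gives a lift $\delta:X_n\to K_n$ of $\chi$. Projecting $\Z/n$ onto its $p$-primary subgroup, we obtain a map $X_n\to K_q$. All fiber products in this paper are homotopy fiber products.

\begin{theorem}\label{thmSplit}
With the notation of Theorem \ref{thmMain}, there is an equivalence of $K(2)$-local $E$-modules, natural in the space $S$ over $K_q$,
\[E[S\times_{K_q}X_n]\simeq\bigoplus_{d\mid q}\ \bigoplus_{I_d}E[S\times_{K_q}K_d].\]
\end{theorem}

Kono and Yagita \cite{KoYa} conjectured that the Brown--Peterson cohomology of the classifying space of a compact Lie group is even. The analogous conjecture for the Morava $K$-theory of finite groups was disproved by Kriz \cite{Kr}, and his counterexample occurs at height $2$. Theorem \ref{thmSplit} shows that there is no such example among connected groups of type $A$, whatever their fundamental group.

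\begin{theorem}\label{thmTypeA}
Let $G$ be a compact connected Lie group such that every simple factor of its Lie algebra is some $\mathfrak{su}_n$. Then $E^*(BG)$ and $K(2)^*(BG)$ vanish in odd degrees, and $E^0(BG)$ is a product of copies of $E_0$. The restriction map
\[E^0(BG)\rightarrow\prod_A E^0(BA),\]
where $A$ runs over the closed abelian subgroups of $G$, is injective.
\end{theorem}

\begin{remark}
The proofs rest on a numerical coincidence. The subgroup $(\Z/n)^2$ of $PU_n$ has $n^2$ characters, and for $n$ a power of $p$ the $n$-torsion of a formal group of height $h$ has order $n^h$. These numbers agree for $h=2$. We claim nothing at greater heights, and we do not determine the integral cohomology or the Chow ring of $BPGL_n$.
\end{remark}

Several of the tools are borrowed. Restriction to the subgroup generated by the clock and shift matrices is the basic device of \cite{Vi} and \cite{Gu1}. Evaluation at torsion points of the formal group comes from the character theory of Hopkins, Kuhn and Ravenel \cite{HKR}. The cell decomposition of Section \ref{SecCells} is a topological form of Karpenko's decomposition of relative cellular varieties \cite{Kar}. We also use the ambidexterity theorem of Hopkins and Lurie \cite{HL}.

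Section \ref{SecEM} sets up local systems and recalls what we need about the spaces $K_d$. In Section \ref{SecNumber} we compute some characteristic numbers of Grassmannians, and in Section \ref{SecCells} we decompose the fiber products $X_n\times_\cK X_a$. The main induction is carried out in Section \ref{SecDet}. Section \ref{SecAbelian} treats abelian subgroups and completes the proof of Theorem \ref{thmMain}. Theorems \ref{thmSplit} and \ref{thmTypeA} are proved in Section \ref{SecTypeA}.

\section{Local systems and the Eilenberg--Mac Lane spaces $K(\Z/d,2)$}\label{SecEM}
Let $\Mod$ be the $\infty$-category of $K(2)$-local $E$-modules. Sums and tensor products are formed in $\Mod$. We call an object \emph{free} if it is a sum of copies of $E$. Its $\pi_0$ is then the $\m$-adic completion of a free $E_0$-module.

We use the following standard facts (see \cite[Section 8 and Appendix A]{HS}). A retract of a free object is free. A map of free objects is an equivalence if it induces an isomorphism on $\pi_0/\m$. For a space $Y$, the object $E[Y]$ is free if and only if $K(2)_*(Y)$ is even. In that case $E^*(Y)$ is even, and $E^0(Y)$ is the $E_0$-dual of $\pi_0E[Y]$.

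We fix a complex orientation $x\in E^0(\CP^\infty)$, so that Chern classes and Gysin maps have degree $0$. We write $+_F$ for its formal group law and $[n](t)$ for the $n$-series.

For a space $S$, let $\Loc(S)$ be the $\infty$-category of functors $S\to\Mod$, with unit $\one$. Equivalences in $\Loc(S)$ are detected on stalks. A space $Y$ over $S$ defines an object $M_S(Y)$ whose stalks are $E[Y_s]$, where the $Y_s$ are the homotopy fibers. Thus $\colim M_S(Y)=E[Y]$. For $g:S'\to S$, the functor $g^*$ has a left adjoint $g_!$, and we have
\begin{align*}
g^*M_S(Y)&\simeq M_{S'}(S'\times_SY), & g_!M_{S'}(Y')&\simeq M_S(Y'),\\
M_S(Y_1\times_SY_2)&\simeq M_S(Y_1)\otimes M_S(Y_2), & g_!(\mathcal{F}\otimes g^*\mathcal{G})&\simeq g_!\mathcal{F}\otimes\mathcal{G}.
\end{align*}
Classes in $E^0(Y)$ act on $M_S(Y)$ by cap product. The action of $E^0(S)$ commutes with all morphisms of $\Loc(S)$.

If a compact Lie group $H$ acts on a space $Z$, with Borel construction $Z_{hH}$, we abbreviate $M_{BH}(Z_{hH})$ to $M_H(Z)$. An equivariant holomorphic submersion $Z'\to Z$ of compact complex manifolds has a Gysin map $M_H(Z)\to M_H(Z')$. It is given by the Pontryagin--Thom collapse and the Thom isomorphism, and on stalks it is the usual Gysin map. When $Z$ is a point we denote it by $[Z']:\one\to M_H(Z')$.

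\begin{theorem}[Ravenel--Wilson, Hopkins--Lurie]\label{thmEM}
There is a class $w\in E^0(\cK)$ such that the following hold for every power $d$ of $p$.
\begin{enumerate}
\item The object $E[K_d]$ is free of rank $d$, and $E^0(K_d)=\Lambda_d$.
\item The algebra $\pi_0E[K_d]/\m$ is generated by the image of the map induced by the cup product $B\Z/d\times B\Z/d\to K_d$.
\item The functors $\colim$ and $\lim$ from $\Loc(K_d)$ to $\Mod$ are naturally equivalent.
\item The functor $\lim$ lifts to an equivalence from $\Loc(K_d)$ to the $\infty$-category of objects of $\Mod$ with an action of the cyclic group $C_d$. A generator of $C_d$ acts on homotopy groups by $w$.
\end{enumerate}
\end{theorem}

Parts (1) and (2) go back to \cite{RW}; see \cite[Sections 2 and 3]{HL} for a treatment at all primes. Part (3) is \cite[Theorem 5.2.1]{HL}. Part (4) combines the equivalence of $\Loc(K_d)$ with modules over $E^{K_d}$ \cite[Theorem 5.4.3]{HL} and the equivalence of algebras $E^{K_d}\simeq E[C_d]$ \cite[Corollary 5.3.26]{HL}. See also \cite{CSY} for (3) and \cite{BCSY} for (4).

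The group ring $\Lambda_d$ is self-dual, so $\pi_0E[K_d]\cong\Lambda_d$ as an $E_0[w]$-module. If $n$ has $p$-part $q$, then $K_q\to K_n$ is an equivalence on mod $p$ homology, hence on $E[-]$.

\section{Characteristic numbers of Grassmannians}\label{SecNumber}
In this section $n>1$ is a power of $p$. Let $\cS$ be the tautological bundle on a Grassmannian of $n$-planes, and put $s=c_1(\det\cS^*)$.

\begin{proposition}\label{proNumber}
Let $i\geq1$. The element
\[\int_{\Gr_n(\C^{in})}s^l\ \in E_0\]
lies in $\m$ for $l\geq i$, and is a unit for $l=i-1$.
\end{proposition}

\begin{proof}
Let $V=\C^n$. Let $A\cong(\Z/n)^2$ be the subgroup of $PU(V)=SU(V)/\mu_n$ generated by the cyclic shift and by $\operatorname{diag}(1,\zeta,\dots,\zeta^{n-1})$, where $\zeta$ is a primitive $n$th root of unity. The preimage of $A$ in $SU(V)$ acts irreducibly on $V$, and $\End V$ contains each character of $A$ exactly once.

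The group $A$ acts on $Z=\Gr_n(V\otimes\C^i)$. It also acts on $\det\cS$, because $\mu_n$ acts trivially there. Our integral is therefore the augmentation of an equivariant integral
\[J_l\in E^0(BA)=E_0[[x_1,x_2]]/([n](x_1),[n](x_2)).\]
This ring is local.

Choose a local homomorphism from $E_0$ to a complete discrete valuation ring $\cO$ of characteristic $0$ whose maximal ideal contains all $n^2$ roots of $[n](t)$. These roots are simple, and under $+_F$ they form a group isomorphic to $(\Z/n)^2$. An isomorphism $\lambda\mapsto a_\lambda$ from the character group of $A$ to the group of roots defines a local homomorphism
\[\theta:E^0(BA)\to\cO,\qquad\theta(c_1(\lambda))=a_\lambda.\]
It suffices to show that $\theta(J_l)=0$ for $l\geq i$, and that $\theta(J_{i-1})$ is a unit. We have $a_\lambda\neq0$ for every nontrivial $\lambda$. We may therefore compute $\theta(J_l)$ in $\cO[1/p]$ by the fixed point formula \cite{tD1}, \cite{Qu}.

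Since $V$ is irreducible, the fixed locus is
\[Z^A=\{V\otimes\ell\mid\ell\subset\C^i\textrm{ a line}\}\cong\CP^{i-1}.\]
Let $T$ be its tangent bundle and $t$ its hyperplane class. The group $A$ acts trivially on $\det V$, so $s$ restricts to $[n](t)$. The tangent bundle of $Z$ restricts to $\End V\otimes T$, so the normal bundle is the sum of the bundles $\lambda\otimes T$ over the nontrivial characters $\lambda$. By the Euler sequence, its Euler class is sent by $\theta$ to
\[\frac{g(t)^i}{g(0)},\qquad\textrm{where }g(t)=\prod_{\lambda\neq1}(t+_Fa_\lambda).\]
The series $[n](t)$ and $t\,g(t)$ both have Weierstrass degree $n^2$, and they have the same $n^2$ roots. Hence $[n](t)=U(t)\,t\,g(t)$ for a unit $U(t)\in\cO[[t]]$. We obtain
\[\theta(J_l)=\int_{\CP^{i-1}}t^l\,U(t)^l\,g(0)\,g(t)^{l-i}.\]
On $\CP^{i-1}$ we have $t^i=0$ and $\int t^{i-1}=1$. So the right side is $0$ for $l\geq i$, and is the unit $U(0)^{i-1}$ for $l=i-1$.
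\end{proof}

Let $b_0,b_1,\dots$ be the basis of $\pi_0E[\CP^\infty]/\m$ dual to the powers of $x$. Let $\det$ denote the map from a Grassmannian to $\CP^\infty$ that classifies $\det\cS^*$. Pairing with the powers of $x$ gives the following.

\begin{corollary}\label{corTriangular}
For $0\leq r<i$, the class $\det_*\big(s^{i-1-r}\cap[\Gr_n(\C^{in})]\big)$ is, modulo $\m$, a nonzero multiple of $b_r$ plus a linear combination of $b_0,\dots,b_{r-1}$.
\end{corollary}

\section{Fiber products over $K(\Z,3)$}\label{SecCells}
The space $X_a$ is the homotopy quotient of $BU_a$ by $BU_1$, acting by tensor product. Consequently
\[X_a\times_\cK X_b\simeq B\big((U_a\times U_b)/U_1\big).\]
This has two geometric descriptions. First, the group $(U_a\times U_b)/U_1$ is the stabilizer of an $a$-plane in $PU_{a+b}$. So, over $\cK$,
\begin{equation}\label{eq:Levi}
X_a\times_\cK X_b\simeq\Gr_a(\C^{a+b})_{hPU_{a+b}}.
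\end{equation}
Second, the same group acts on the contractible space of isometric embeddings $\C^a\to\C^b\otimes\C^\infty$, and its normal subgroup $U_a$ acts freely. So for any homomorphism $H\to PU(W)$ of compact Lie groups we have, over $BH$,
\begin{equation}\label{eq:Gr}
BH\times_\cK X_a\simeq\Gr_a(W\otimes\C^\infty)_{hH}.
\end{equation}

The map $\delta:X_n\to K_n$ is obtained from $\det:BU_n\to BU_1$ by taking homotopy quotients by $BU_1$, which acts on the target through the $n$th power.

\begin{lemma}\label{lemDet}
Suppose that $H\to PU(W)$ is lifted to $U(W)/\mu_n$. Then there is an equivalence $BH\times_\cK K_n\simeq BH\times\CP^\infty$ over $BH$, under which the base change of $\delta$ is the map
\[\Gr_n(W\otimes\C^\infty)_{hH}\to BH\times\CP^\infty\]
classifying the equivariant line bundle $\det\cS^*$.
\end{lemma}

\begin{proof}
The map $BH\to\cK$ lifts to $K_n$, so the principal $\CP^\infty$-fibration $BH\times_\cK K_n\to BH$ is trivial. After a choice of trivialization and of sign, the base change of $\delta$ classifies a line bundle that agrees with $\det\cS^*$ on the fiber. The fiber is simply connected, so the two line bundles differ by one pulled back from $BH$. We absorb that one into the trivialization.
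\end{proof}

The lemma applies in particular to $H=PU_n=SU_n/\mu_n$ and $W=\C^n$.

Now let $V=\C^n$ and $G=PU(V)$. For $1\leq a\leq n$, let $\Sigma_a$ be the set of sequences $j=(j_1,j_2,\dots)$ of non-negative integers with sum $a$. For $j\in\Sigma_a$ put
\[Y_j=\prod_i\Gr_{j_i}(V).\]

\begin{lemma}\label{lemCells}
There is an equivalence in $\Loc(X_n)$
\[\bigoplus_{j\in\Sigma_a}M_G(Y_j)\xrightarrow{\ \simeq\ }M_G\big(\Gr_a(V\otimes\C^\infty)\big).\]
If $a=n$ and $j_i=n$ for some $i$, so that $Y_j$ is a point, the corresponding component is $[\Gr_n(V\otimes\C^i)]$ followed by the inclusion.
\end{lemma}

\begin{proof}
Let $e_1,e_2,\dots$ be the standard basis of $\C^\infty$ and put $F_i=V\otimes\C^i$. Let $R_j$ be the variety of pairs consisting of a point $(T_i)\in Y_j$ and a chain $0=S_0\subset S_1\subset\cdots$ with
\[\dim S_i=j_1+\dots+j_i,\qquad S_i\subset F_{i-1}\oplus(T_i\otimes e_i).\]
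Then $R_j\to Y_j$ is a $G$-equivariant finite tower of Grassmann bundles. The chain is eventually constant, and its final value defines a map $R_j\to\Gr_a(V\otimes\C^\infty)$. We take as $j$th component the Gysin map $M_G(Y_j)\to M_G(R_j)$ followed by this map. If $j_i=n$, then $R_j=\Gr_n(F_i)$, which gives the last assertion.

We check on stalks that the sum of the components is an equivalence. Let $R_j^\circ\subset R_j$ be the dense open subset on which $S_i\cap F_{i-1}=S_{i-1}$ for all $i$. It is a tower of affine space bundles over $Y_j$, and it maps isomorphically onto
\[\{S\mid\dim(S\cap F_i)=j_1+\dots+j_i\textrm{ for all }i\}.\]
These subsets stratify $\Gr_a(V\otimes\C^\infty)$. The preimages in $R_j^\circ$ of the Schubert cells of $Y_j$, for all $j$, therefore pave the Grassmannian by affine spaces.

In integral homology, our map takes the class of the closure of a Schubert cell to the class of the closure of its preimage. So it is an isomorphism there. All the spaces involved have only even cells, and Gysin maps commute with the Thom map $MU\to H\Z$. By the graded Nakayama lemma the map is an isomorphism in $MU$-homology, and hence in $E$-homology.
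\end{proof}

In particular, taking $j=(a,0,0,\dots)$ and using \eqref{eq:Gr}, we see that
\begin{equation}\label{eq:retract}
M_G(\Gr_a(V))\textrm{ is a retract of }\chi^*M_\cK(X_a).
\end{equation}

\section{The splitting of the determinant}\label{SecDet}
We first show that $\delta$ has a section in the category of local systems.

\begin{proposition}\label{proSection}
Let $n>1$ be a power of $p$. The map $M_{K_n}(X_n)\to\one$ induced by $\delta$ has a section in $\Loc(K_n)$.
\end{proposition}

\begin{proof}
Let $A=(\Z/n)^{2m}$, and let $\beta:BA\to K_n$ be the sum of $m$ cup products. The algebra $\pi_0E[K_n]/\m$ is finite dimensional and $E[BA]$ is free. By Theorem \ref{thmEM}(2) and Nakayama's lemma, $\beta$ is surjective on $\pi_0E[-]$ for large $m$. Fix such an $m$.

The central extension of $A$ by $\mu_n$ classified by $\beta$ is a Heisenberg group. It acts on $W=(\C^n)^{\otimes m}$ by tensor products of clock and shift matrices. This gives a homomorphism $A\to U(W)/\mu_n$, to which Lemma \ref{lemDet} applies.

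For $r\geq0$ put $i_r=(r+1)n^{m-1}$, so that $W\otimes\C^{r+1}$ has dimension $i_rn$. The classes $s^{i_r-1-r}\cap[\Gr_n(W\otimes\C^{r+1})]$ define the first map in
\[\bigoplus_{r\geq0}\one\rightarrow M_A\big(\Gr_n(W\otimes\C^\infty)\big)\xrightarrow{\det}M_A(\CP^\infty).\]
By Corollary \ref{corTriangular}, the composite is an equivalence on stalks, hence an equivalence. Taking colimits, we find that
\[BA\times_\cK X_n\to BA\times_\cK K_n\]
is surjective on $\pi_0E[-]$. So is the projection $BA\times_\cK K_n\to K_n$, because $\beta$ factors through it. The composite of these two maps factors through $\delta$. Therefore $\delta$ is surjective on $\pi_0E[-]$.

By Theorem \ref{thmEM}(3), the map $\pi_0\lim M_{K_n}(X_n)\to\pi_0\lim\one$ is then surjective. A preimage of the identity of $\one$ is the required section.
\end{proof}

\begin{remark}
Let $S$ be any space and let $\alpha\in H^3(S;\Z)$ be killed by $n$, a power of $p$. The class $\alpha$ comes from a $PU_n$-bundle exactly when $S\times_\cK X_n\to S$ has a section. This often fails, and measuring the failure is the topological period-index problem of Antieau and Williams \cite{AW}. By Proposition \ref{proSection}, the map $E[S\times_\cK X_n]\to E[S]$ always has a section. In this sense period equals index at height two, in analogy with de Jong's theorem for surfaces \cite{dJ}.
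\end{remark}

Put
\[\cM_n=M_\cK(X_n),\qquad\cN_d=M_\cK(K_d).\]
For $d$ a power of $p$, let $\cP_d\subset\Loc(\cK)$ be the class of retracts of countable sums of the objects $\cN_e$ with $e\mid d$. It is closed under retracts and countable sums.

If $e\mid e'$, then $K_e\to\cK$ lifts to $K_{e'}$, so $K_e\times_\cK K_{e'}\simeq K_e\times\CP^\infty$ over $K_e$. Hence $\cN_e\otimes\cN_{e'}$ is a countable sum of copies of $\cN_e$, and
\begin{equation}\label{eq:tensor}
\cP_d\otimes\cP_{d'}\subset\cP_{\min(d,d')}.
\end{equation}

\begin{proposition}\label{proInduction}
Let $n\geq1$ have $p$-part $q$. Then $\cM_n\in\cP_q$. If $n=q>1$, then $\cM_n\simeq\cN_n\oplus\mathcal{C}$ with $\mathcal{C}\in\cP_{n/p}$.
\end{proposition}

\begin{proof}
We use induction on $n$, starting from $\cM_1=\cN_1$. Let $V=\C^n$ and $G=PU(V)$.

Suppose first that $n\neq q$. Capping $[\Gr_q(V)]$ with the top Chern class of the tangent bundle gives a map $\one\to M_G(\Gr_q(V))$. Its composite with the projection to $\one$ is, on stalks, multiplication by the Euler characteristic $\binom{n}{q}$. This is prime to $p$ by Lucas's theorem, so $\one$ is a retract of $M_G(\Gr_q(V))$. Apply $\chi_!$ and use \eqref{eq:Levi}. We find that $\cM_n$ is a retract of $\cM_q\otimes\cM_{n-q}$, which lies in $\cP_q$ by induction and \eqref{eq:tensor}.

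Suppose now that $n=q>1$, and let $\iota:K_n\to\cK$ be the canonical map. By Proposition \ref{proSection} we have $M_{K_n}(X_n)\simeq\one\oplus\mathcal{C}'$, where $\mathcal{C}'$ is the fiber of the map to $\one$. Thus
\[\cM_n\simeq\cN_n\oplus\mathcal{C},\]
where $\mathcal{C}=\iota_!\mathcal{C}'$ is the fiber of $\delta:\cM_n\to\cN_n$.

The object $\iota^*\cN_n$ is a sum of copies of $\one$. So $\mathcal{C}$ is a retract of
\[\iota_!(\mathcal{C}'\otimes\iota^*\cN_n)\simeq\mathcal{C}\otimes\cN_n,\]
which is in turn a retract of $\mathcal{C}\otimes\cM_n\simeq\chi_!\chi^*\mathcal{C}$. It therefore suffices to show that $\chi_!\chi^*\mathcal{C}\in\cP_{n/p}$.

By Lemma \ref{lemDet}, the object $\chi^*\mathcal{C}$ is the fiber of
\[\det:M_G\big(\Gr_n(V\otimes\C^\infty)\big)\to M_G(\CP^\infty).\]
Decompose the source by Lemma \ref{lemCells}. The summands for which $Y_j$ is a point are given by the classes $[\Gr_n(V\otimes\C^i)]$, for $i\geq1$. By Corollary \ref{corTriangular} with $r=i-1$, their sum maps to $M_G(\CP^\infty)$ by an equivalence. The fiber of $\det$ is then equivalent to the sum of the other summands:
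\[\chi^*\mathcal{C}\simeq\bigoplus_{j\in\Sigma_n,\ \textrm{all }j_i<n}M_G(Y_j).\]

Let $a_1,\dots,a_m$ be the nonzero entries of such a sequence $j$. By \eqref{eq:retract}, the object $M_G(Y_j)$ is a retract of
\[M_G(\Gr_{a_1}(V))\otimes\chi^*(\cM_{a_2}\otimes\dots\otimes\cM_{a_m}).\]
By \eqref{eq:Levi} and the projection formula, $\chi_!M_G(Y_j)$ is a retract of
\[\cM_{a_1}\otimes\cM_{n-a_1}\otimes\cM_{a_2}\otimes\dots\otimes\cM_{a_m}.\]
Every index here lies strictly between $0$ and $n$, so its $p$-part divides $n/p$. By induction and \eqref{eq:tensor}, this tensor product lies in $\cP_{n/p}$.
\end{proof}

To pass from retracts to sums we need a Krull--Schmidt argument.

\begin{lemma}\label{lemKS}
Let $M=\bigoplus_{d\mid q}\Lambda_d\otimes_{E_0}F_d$, where each $F_d$ is the completion of a free $E_0$-module. Every $E_0[w]$-linear retract of $M$ is isomorphic to $\bigoplus_{d\mid q}\Lambda_d\otimes_{E_0}F_d'$, where $F_d'$ is a summand of $F_d$ and is the completion of a free module.
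\end{lemma}

\begin{proof}
Modulo $\m$, the $\Lambda_d$ become the pairwise non-isomorphic indecomposable modules $\kappa[w]/(w-1)^d$. Reducing the diagonal entries of an endomorphism modulo $(\m,w-1)$ therefore defines a ring homomorphism
\[\End_{E_0[w]}(M)\to\prod_{d\mid q}\End_\kappa(F_d/\m).\]
Let $J$ be its kernel. Modulo $\m$, an element of $J$ is a matrix with entries in the radical of the finite dimensional algebra $\End(\bigoplus_d\Lambda_d/\m)$, so it is nilpotent. Hence the elements of $1+J$ are automorphisms of $M/\m$, and so of $M$.

Let $\epsilon$ be an idempotent endomorphism of $M$. Choose bases of the spaces $F_d/\m$ that diagonalize its reduction, and lift them to topological bases of the $F_d$. This gives a diagonal idempotent $\epsilon_0$ with $\epsilon-\epsilon_0\in J$. The element $\epsilon\epsilon_0+(1-\epsilon)(1-\epsilon_0)$ lies in $1+J$ and conjugates $\epsilon_0$ to $\epsilon$.
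\end{proof}

\begin{corollary}\label{corFree}
The object $E[X_n]$ is free. There are countable sets $I_d$, for $d\mid q$, such that $\pi_0E[X_n]$ is the $\m$-adic completion of $\bigoplus_d\bigoplus_{I_d}\Lambda_d$, and $E^0(X_n)\cong\prod_d\Lambda_d^{\,I_d}$. If $n=q$, then $I_n$ has one element.
\end{corollary}

\begin{proof}
Take colimits in Proposition \ref{proInduction}. Then $E[X_n]$ is a retract of a countable sum of objects $E[K_d]$, compatibly with the action of $w$. Now apply Lemma \ref{lemKS} and dualize. When $n=q>1$, apply the lemma to $\pi_0\colim\mathcal{C}$, which involves only the $\Lambda_d$ with $d<n$.
\end{proof}

This proves Theorem \ref{thmMain}, except for the assertion that $I_d$ is infinite for $d<n$.

\section{Abelian subgroups, the proof of Theorem \ref{thmMain}}\label{SecAbelian}
The next lemma is a version for compact Lie groups of the Artin induction theorem of \cite{HKR}.

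\begin{lemma}\label{lemArtin}
Let $G$ be a compact Lie group. There are finitely many closed abelian subgroups $A_1,\dots,A_m$ such that the kernel of $E^0(BG)\to\prod_iE^0(BA_i)$ is killed by a positive integer.
\end{lemma}

\begin{proof}
Let $Z$ be the flag manifold of a faithful unitary representation of $G$. It is a finite $G$-complex with abelian isotropy groups, and $E^0(BG)$ injects into $E^0(Z_{hG})$. So a class in $E^0(BG)$ that vanishes on all closed abelian subgroups is nilpotent.

Every closed abelian subgroup $A$ lies in an isotropy group $B$ of $Z$. If $N_G(A)/A$ is finite, then $A$ contains the identity component of $B$. Hence the closed abelian subgroups with $N_G(A)/A$ finite fall into finitely many conjugacy classes. Let $A_1,\dots,A_m$ represent them.

For a closed subgroup $A$, let $\varphi_A$ be the homomorphism on the Burnside ring of $G$ given by the Euler characteristic of the $A$-fixed points. For a suitable ordering, the matrix $\varphi_{A_j}(G/A_i)$ is triangular with nonzero diagonal entries. So there are an integer $N>0$ and an integral combination $z$ of the classes $[G/A_i]$ with $\varphi_{A_j}(z)=N$ for all $j$.

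Let $A$ be any closed abelian subgroup, and $T$ a maximal torus of its centralizer. Then $\varphi_A=\varphi_{AT}$, and $AT$ is conjugate to some $A_j$. Thus $\varphi_A(z)=N$. Elements of a Burnside ring are determined by these Euler characteristics, so $z-N$ restricts to zero on every closed abelian subgroup.

The Burnside ring maps naturally to $E^0(BG)$, sending $[G/A]$ to the transfer $\operatorname{tr}_A^G(1)$ (see \cite{tD2}). By the first paragraph, the image of $z-N$ is nilpotent. So some power of $N$ lies in the ideal generated by the classes $\operatorname{tr}_{A_i}^G(1)$. By the projection formula, this ideal kills every class that vanishes on all the $A_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmMain}]
Let $R=E^0(X_n)$ and let $d\mid q$. We find the size of $I_d$ by computing Krull dimensions.

For a closed subgroup $H\subset U_N$, the module $E^*(BH)$ is finitely generated over the Noetherian ring $E^*(BU_N)$. This is Venkov's argument, applied to the spectral sequence of the fibration $BH\to BU_N$ with compact fiber $U_N/H$. So $R$ is a Noetherian local ring, and $E^0(BA)$ is finite over $R$ for each closed subgroup $A\subset PU_n$. By Corollary \ref{corFree}, $R$ is torsion-free and $w^q=1$ in $R$. By Lemma \ref{lemArtin}, $R$ embeds in a finite product of rings $E^0(BA)$ with $A$ abelian.

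Let $\Phi_d$ be the $d$th cyclotomic polynomial. For an $R$-algebra $R'$ put
\[R'\langle d\rangle=R'[1/p]/\Phi_d(w),\]
which is a direct factor of $R'[1/p]$. Then $\dim R\langle d\rangle$ is the maximum of $\dim E^0(BA)\langle d\rangle$ over the closed abelian subgroups $A$. If $A$ has dimension $\rho$, then $E^0(BA)$ is finite and free over $E_0[[t_1,\dots,t_\rho]]$. So $E^0(BA)\langle d\rangle$ is either zero or of dimension $\rho+1$. We claim that
\begin{equation}\label{eq:dim}
\dim R\langle d\rangle=n/d.
\end{equation}

Suppose that $E^0(BA)\langle d\rangle\neq0$, and let $e$ be the order of the Brauer class in $H^3(BA;\Z)$. The map $BA\to\cK$ lifts to $K_e$, so $w^e=1$ in $E^0(BA)$. Hence $d\mid e$. Let $\tilde A\subset U_n$ be the preimage of $A$. Taking determinants shows that each irreducible constituent of the $\tilde A$-module $\C^n$ has dimension divisible by $e$, so there are at most $n/d$ constituents. The identity component of $\tilde A$ is central, and thus acts on each constituent by scalars. Therefore $\rho\leq n/d-1$.

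Conversely, $E^0(X_d)\langle d\rangle\neq0$ by the last assertion of Corollary \ref{corFree}. So $E^0(BA)\langle d\rangle\neq0$ for some closed abelian subgroup $A\subset PU_d$. Let $T$ be a maximal torus of $PU_{n/d}$. The tensor product embeds $A\times T$ in $PU_n$, and the Brauer class of $A\times T$ is pulled back from $A$. Since $\dim T=n/d-1$, this proves \eqref{eq:dim}.

Let $R_d$ be the image of $R$ in $R\langle d\rangle$, that is, $R/\Phi_d(w)$ modulo its $p$-power torsion. It is a local ring of dimension $n/d+1$. The module $\Lambda_e/\Phi_d(w)$ is killed by $p$ if $e<d$. If $e\geq d$, it is the regular local ring $D=E_0[w]/\Phi_d(w)$, of dimension $2$. Hence $R_d\cong\prod_{e\geq d}D^{I_e}$ as a $D$-module. Dividing by a regular system of parameters of $D$, we obtain a local ring
\[\overline R_d=R_d/(\m,w-1)\cong\prod_{e\geq d}\kappa^{I_e},\qquad\dim\overline R_d=n/d-1.\]

If $d=q<n$, then $\overline R_d=\kappa^{I_d}$ has positive dimension, so $I_d$ is infinite. If $d<q$, then $\overline R_d$ and $\overline R_{pd}$ are both quotients of $R/(\m,w-1)=\prod_e\kappa^{I_e}$, and the second is the quotient of the first by the ideal $\kappa^{I_d}$. The two rings are nonzero and have different dimensions. So this ideal has infinite length, and again $I_d$ is infinite.
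\end{proof}

\section{Groups of type $A$, the proofs of Theorems \ref{thmSplit} and \ref{thmTypeA}}\label{SecTypeA}
We begin by showing that the local systems in question are determined by their global homology.

\begin{lemma}\label{lemRigid}
Let $\mathcal{F}\in\Loc(K_q)$. Suppose that $\colim\mathcal{F}$ is free, and that its $\pi_0$ is isomorphic, as an $E_0[w]$-module, to the completion of $\bigoplus_{d\mid q}\bigoplus_{I_d}\Lambda_d$. Then
\[\mathcal{F}\simeq\bigoplus_{d\mid q}\bigoplus_{I_d}M_{K_q}(K_d).\]
\end{lemma}

\begin{proof}
By parts (3) and (4) of Theorem \ref{thmEM}, $\mathcal{F}$ corresponds to a free object $P\in\Mod$ with an action of $C_q$. By hypothesis $\pi_0P$ is a completed sum of permutation modules $E_0[C_q/C]$.

Let $C\subset C_q$ be a subgroup. As a $C$-module, $\pi_0P$ is a finite sum of modules induced from torsion-free trivial modules over subgroups. A finite cyclic group has no odd cohomology with coefficients in a torsion-free trivial module. So $H^a(C;\pi_bP)$ vanishes unless $a$ and $b$ are both even. In particular the obstruction groups $H^{b+1}(C;\pi_bP)$ vanish, and every $C$-invariant element of $\pi_0P$ lifts to $\pi_0(P^{hC})$. Such a lift is the same as an equivariant map $E[C_q/C]\to P$.

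Choosing lifts of the generators gives an equivariant map from a sum of objects $E[C_q/C]$ to $P$, which is an isomorphism on homotopy groups. The same argument shows that $M_{K_q}(K_d)$ corresponds to $E[C_q/C]$, where $C$ has index $d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmSplit}]
The projection $K_n\to K_q$ is a retraction of the inclusion $K_q\to K_n$, and the inclusion induces an isomorphism on $E^0$. So the projection pulls $w$ back to $w$. By Corollary \ref{corFree} and Lemma \ref{lemRigid}, we have
\begin{equation}\label{eq:split}
M_{K_q}(X_n)\simeq\bigoplus_{d\mid q}\bigoplus_{I_d}M_{K_q}(K_d).
\end{equation}
Now pull back to $S$ and take the colimit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmTypeA}]
Let $Z$ be the center of $G$. Then $G/Z=\prod_iPU_{n_i}$, and $G$ is the pushout of the central extension $\prod_iSU_{n_i}$ along a homomorphism $\prod_i\mu_{n_i}\to Z$. Dividing $G$ by a finite central subgroup of order prime to $p$ does not change $E[BG]$. So, in proving that $E[BG]$ is free, we may assume that this homomorphism factors through $\prod_i\mu_{q_i}$, where $q_i$ is the $p$-part of $n_i$.

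Then $BG$ is the homotopy fiber of the composite
\[\prod_iX_{n_i}\to\prod_iK_{q_i}\to B^2Z.\]
Take the external tensor product of the equivalences \eqref{eq:split}, pull it back to the homotopy fiber of the second map, and pass to the colimit. This exhibits $E[BG]$ as a sum of objects $E[Y]$, where each $Y$ is the homotopy fiber of a map
\[B^2\Big(\prod_i\mu_{d_i}\Big)\to B^2Z,\qquad d_i\mid q_i,\]
induced by a group homomorphism.

Such a space $Y$ has the homotopy type of a connected topological abelian group. Its $\pi_1$ is finite, its $\pi_2$ is finitely generated, and its other homotopy groups vanish. So it is a finite product of spaces of the forms $B\Z/e$, $K(\Z/e,2)$ and $\CP^\infty$. Each of these has free $E[-]$, and hence so does $Y$.

Therefore $E[BG]$ is free, which gives the first assertions of the theorem. In particular $E^0(BG)$ is torsion-free, and the last assertion follows from Lemma \ref{lemArtin}.
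\end{proof}

\end{document}
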